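\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hyp}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Sh}{\mathrm{Sh}}
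\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Xo}{X^{\mathrm{ord}}}
\newcommand{\cc}{\mathtt{c}}
\newcommand{\ta}{\mathtt{a}}
\newcommand{\td}{\mathtt{d}}
\newcommand{\te}{\mathtt{e}}
\newcommand{\tq}{\mathtt{q}}
\newcommand{\tp}{\mathtt{t}}
\newcommand{\pr}{\mathtt{pr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tV}{\widetilde{V}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Diagonal cycles in Taylor--Wiles families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $p$-adic Abel--Jacobi class of the Gan--Gross--Prasad diagonal cycle for $\mathrm{GL}_n\times\mathrm{GL}_{n+1}$, if non-zero, spans the Bloch--Kato Selmer group. We assume the same description of the cohomology of unitary Shimura varieties as Lai and Skinner. The only other hypothesis is that the Galois representations of the two factors are irreducible, which is conjectured always to hold. The prime $p$ is arbitrary, and the tensor product may be reducible.
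\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a prime $p$ and a CM extension $E/F$. Consider regular algebraic conjugate self-dual cuspidal representations $\Pi_n$ of $\GL_n(\A_E)$ and $\Pi_{n+1}$ of $\GL_{n+1}(\A_E)$. Write $V_n$ and $V_{n+1}$ for their semisimple Galois representations, with coefficients in a finite extension $\Phi$ of $\Q_p$, and put
\[
V=(V_n\otimes V_{n+1})(n).
\]
Suppose that the weights are perfectly interlacing and that the root number is $-1$. The diagonal cycle of the arithmetic Gan--Gross--Prasad conjecture then gives a class $z_E\in\h^1_f(E,V)$, and one expects
\begin{equation}\label{eq:BK}
z_E\neq0\implies\dim_\Phi\h^1_f(E,V)=1.\tag{$\dagger$}
\end{equation}

Lai and Skinner extend $z_E$ to a split anticyclotomic Euler system. Using work of Jetchev--Nekov\'a\v r--Skinner, they deduce \eqref{eq:BK} from Hypothesis~\ref{hyp} below and three conditions \cite[Theorem 1.4]{LS}:
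\begin{itemize}
\item[(i)] $V$ is absolutely irreducible;
\item[(ii)] some $\sigma\in\Gal_{E[1](\mu_{p^\infty})}$ has one-dimensional coinvariants on $V$, where $E[1]$ is the ring class field of conductor $1$;
\item[(iii)] either $\Pi_n\boxtimes\Pi_{n+1}$ is ordinary at a split place above $p$, or some element of the same group has no coinvariants on $V$.
\end{itemize}
Conditions (i) and (ii) fail in natural examples. For instance, $V$ has $n$ irreducible summands when $\Pi_n$ and $\Pi_{n+1}$ are symmetric powers of one elliptic curve. In this paper we replace all three conditions by the irreducibility of $V_n$ and of $V_{n+1}$.

\subsection{Main results}
Assume Hypothesis~\ref{hyp}, and assume that $V_n$ and $V_{n+1}$ are absolutely irreducible. Let $(\cdot,\cdot)$ be the pairing which makes $V$ conjugate self-dual, and let $\eta=\pm1$ be its symmetry sign. Our substitute for an Euler system is the following estimate.

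\begin{theorem}[Theorem~\ref{thm:bound}]
Suppose that $z_E\neq0$, and let $z$ be a cocycle for the diagonal cycle class fixed in Subsection~\ref{ss:cycle}. Let $s$ be a cocycle for any class in $\h^1_f(E,V)$. There is a constant $C$ such that
\[
\Big|\big((\gamma-1)^{-1}Az(\gamma),s(\gamma^\cc)\big)+\eta\big((\gamma^{-1}-1)^{-1}As(\gamma),z(\gamma^\cc)\big)\Big|\leq C\|A\|
\]
for every regular $\gamma\in\Gal_E$ (Definition~\ref{def:regular}) and every projector $A$ onto an eigenline of $\gamma$ in $V_{n+1}$.
\end{theorem}

From this we deduce the main theorem.

\begin{theorem}[Theorem~\ref{thm:main}]\label{thm:intro}
Assume Hypothesis~\ref{hyp}. If $V_n$ and $V_{n+1}$ are absolutely irreducible, then
\[
z_E\neq0\implies\h^1_f(E,V)=\Phi\cdot z_E.
\]
\end{theorem}

Under Hypothesis~\ref{hyp}, it follows that \eqref{eq:BK} holds for \emph{every} $p$ if $n\leq2$, or if each $\Pi_m$ is square-integrable at some finite place (Corollary~\ref{cor:all}). When $V$ is reducible, the theorem also shows that the Selmer group vanishes for each summand in which $z_E$ has no component.

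\begin{cor}\label{cor:sym}
Assume Hypothesis~\ref{hyp}. Let $\mathcal A/F$ be a modular elliptic curve without complex multiplication. Take $\Pi_m$ to be the base change to $E$ of its $(m-1)$-st symmetric power \cite{NT2}. For any $p$, if $z_E\neq0$, then exactly one of the groups
\[
\h^1_f\big(E,\mathrm{Sym}^{2k-1}(V_p\mathcal A)(1-k)\big),\qquad1\leq k\leq n,
\]
is non-zero, and that one has dimension $1$.
\end{cor}

These statements compare with earlier work as follows.
\begin{enumerate}
\item Condition (i) implies our irreducibility hypothesis, so Theorem~\ref{thm:intro} contains \cite[Theorem 1.4]{LS}. We do not use the work of Jetchev--Nekov\'a\v r--Skinner. On the other hand, we apply Hypothesis~\ref{hyp} to auxiliary representations of higher level, and not only to the given one.
\item The proof of \cite[Corollary 5.10]{LS} treats a tensor product of Jordan blocks of sizes $n$ and $n+1$ as a single block, whereas it has $n$ blocks. Corollary~\ref{cor:all} gives the conclusion stated there, under weaker assumptions.
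\item In minimal weight, \eqref{eq:BK} is proved in \cite[Theorem 1.1.8]{LTXZZ} for admissible primes, a notion which includes (i). Theorem~\ref{thm:intro} may replace that result in \cite[Theorem C]{DZ}, on $p$-adic $L$-functions with a simple zero.
\item Big image hypotheses have recently been removed from the Euler system argument in other settings. See Xu \cite{Xu}, who builds on work of OpenAI and of Fan--Wan. His argument uses cyclic extensions of the ground field and an irreducible residual representation. Norm relations over abelian extensions hold summand by summand, so they give no way to pass from one summand of $V$ to another.
\end{enumerate}

\subsection{Idea of proof}
We vary $\Pi_{n+1}$ instead of the ground field. The diagonal cycle lifts to level $\Gamma_1(\ell)$, and the zeta integral method of \cite{LSZ,LS} gives a norm relation for the lift. Let $\ell$ tend to $1$ $p$-adically while its Frobenius tends to $\gamma$. For each eigenprojector $A$ of $\gamma$ we obtain a first order deformation of $V_{n+1}$ on which inertia acts by $1+\eps A$, and the cycle class extends to it. Such limits of auxiliary primes are familiar from \cite{NT1,Sweeting}. Global duality applied to the derivative of the class gives the estimate.

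We then let $\gamma$ approach the kernel of the Galois action. The operator $(\gamma-1)^{-1}$ acquires a pole, and the estimate forces a residue to vanish. This takes the place of (ii) and (iii). The projector $A$ mixes the summands of $V$, and this takes the place of (i).

The estimate must be uniform in $\gamma$, but the construction of the deformation loses a power of the discriminant of $\gamma$. In Section~\ref{sec:Igusa} we remove this loss. The Bockstein of the class of the Igusa cover is the Chern class of the Hodge bundle, and the latter extends across the non-ordinary locus. This step is inspired by Flach's classes \cite{Flach} and by the derived Hecke operators of \cite{HV}. We also need to annihilate cohomology outside the middle degree uniformly in the level. Lemma~\ref{lem:Z} does this by an argument with Newton strata in the spirit of \cite{Boyer}. A result of this kind for $\U(n,n)$ is proved in \cite{ACHTW}.

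\subsection{Future work}
We do not prove \eqref{eq:BK} unconditionally. Besides Hypothesis~\ref{hyp}, what remains is the conjecture that a cuspidal $\Pi_m$ has an irreducible Galois representation. The projectors $A$ would preserve any decomposition of $V_n$ or $V_{n+1}$, so avoiding that conjecture would require a different kind of deformation.

\section{General set-up}
From now on $V_n$ and $V_{n+1}$ are absolutely irreducible and $z_E\neq0$.

\subsection{Fields}
Let $\Or$ be the ring of integers of $\Phi$. We enlarge $\Phi$ finitely many times without comment, and fix $\mathbb C\simeq\overline\Q_p$. Norms on $\Phi$-vector spaces are defined by fixed lattices. Let $\chi$ be the $p$-adic cyclotomic character, let $\cc\in\Gal_F$ be a complex conjugation, and write $g^\cc=\cc g\cc$. Cohomology of a variety means geometric \'etale cohomology. A \emph{constant} is independent of the auxiliary prime $\ell$ and of the element $\gamma$ chosen later.

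\subsection{Groups and representations}
We keep the setting of \cite[\S\S2.3, 2.4, 5.4]{LS}. Let $m\in\{n,n+1\}$. There are Hermitian spaces $\mathtt V_n\subset\mathtt V_{n+1}$, of signature $(m-1,1)$ at one real place and definite at the others, and cuspidal representations $\pi_m$ of $\U(\mathtt V_m)$ with base change $\Pi_m$. The Shimura varieties $\Sh_m$ have dimension $m-1$, and they are proper if $F\neq\Q$. The weight of $\pi_m$ defines an $\Or$-local system $\LL_m$ on $\Sh_m$. Perfect interlacing provides a non-zero map $\LL_n^\vee\to\LL_{n+1}|_{\Sh_n}$. We abbreviate $\LL=\LL_{n+1}$.

\begin{hyp}[{\cite[Hypothesis 2.11]{LS}}]\label{hyp}
Let $\pi'$ be a cuspidal representation of $\U(\mathtt V_m)$ which is in the discrete series at infinity, with the same weight as $\pi_m$. It has an attached $m$-dimensional Galois representation $\rho_{\pi'}$, and $\rho_{\pi'}^\cc\simeq\rho_{\pi'}^\vee(1-m)$. The semisimplification of
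\[
\Hom\big(\pi_f'^{\vee},\h^{m-1}(\Sh_m,\LL_m\otimes\overline\Q_p)\big)
\]
is a subrepresentation of $\rho_{\pi'}$. If $\pi'$ is stable (has cuspidal base change), this space is isomorphic to $\rho_{\pi'}$.
\end{hyp}

As in \cite{LS}, we use the endoscopic classification \cite{Mok,KMSW}. If $\rho_{\pi'}$ is absolutely irreducible, then $\pi'$ is stable. A stable $\pi'$ is tempered, and $\rho_{\pi'}$ is pure and compatible with the local Langlands correspondence at all finite places \cite{Car1,Car2}. This has two consequences for stable $\pi'$ on $\U(\mathtt V_{n+1})$.
\begin{itemize}
\item[(G1)] The group $\h^1(E_v,V_n\otimes\rho_{\pi'}(n))$ vanishes if $v\nmid p$. Its subspaces $\h^1_f$ and $\h^1_g$ agree if $v\mid p$.
\item[(G2)] If the level at $p$ is fixed and $v\mid p$, then all the $\rho_{\pi'}$ become semistable over one finite extension of $E_v$, with the same Hodge--Tate weights.
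\end{itemize}
For (G2), recall that a tempered representation has the same parameter as the discrete series from which it is induced. At a given level only finitely many discrete series occur up to unramified twist, so there are finitely many inertial types.

Each $V_m$ has a perfect pairing with $(gx,g^\cc y)=\chi(g)^{1-m}(x,y)$. It is symmetric or alternating by Schur's lemma. The induced pairing on $V$ satisfies
\[
(gx,g^\cc y)=\chi(g)(x,y),\qquad(y,x)=\eta\,(x,y).
\]
We write $A^\dagger$ for the adjoint of an operator $A$. For a cocycle $s$ with values in $V$, put $\bar s(g)=(\,\cdot\,,s(g^\cc))$. The map $s\mapsto\bar s$ identifies $\h^1_f(E,V)$ with $\h^1_f(E,V^\vee(1))$.

\subsection{The diagonal cycle}\label{ss:cycle}
A vector $v\in\pi_{m,f}$ defines a projection $\pr_v:\h^{m-1}(\Sh_m,\LL_m)\to V_m$. The Abel--Jacobi images of the Hecke translates of the diagonal cycle define a $\U(\mathtt V_n)(\A_f)$-invariant linear map
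\[
\cZ:\pi_{n,f}\otimes\pi_{n+1,f}\to\h^1_f(E,V),
\]
and $z_E$ is one of its values \cite[\S2.4]{LS}. Choose vectors with $z:=\cZ(v_n\otimes v_{n+1})\neq0$. Choose neat decomposable levels $K$ fixing $v_{n+1}$ and $K_H\subseteq K\cap\U(\mathtt V_n)(\A_f)$ fixing $v_n$. Put
\[
Y=\Sh_n(K_H),\qquad X_{K'}=\Sh_{n+1}(K'),\qquad X=X_K,\qquad\pr=\pr_{v_{n+1}}.
\]
Let $T_n$ and $T_{n+1}$ be the images of the integral cohomology of $Y$ and $X$ under $\pr_{v_n}$ and $\pr$, and let $T=(T_n\otimes T_{n+1})(n)$.

\subsection{Integral models}
We recall some standard geometry from \cite[\S\S3--4]{RSZ} and \cite[Chapter III]{HT}, supplemented by \cite{Lan,LanStroh} when $F=\Q$. There is a finite Galois extension $E'/\Q$ containing $E$ such that the following holds for all but finitely many primes $\ell$ which split completely in $E'$. Fix $\overline E\hookrightarrow\overline\Q_\ell$, inducing a place $\lambda$ of $E$. Let $K'\subseteq K$ be hyperspecial above $\ell$.
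\begin{itemize}
\item $X_{K'}$ has a smooth model over $\Z_\ell$. The sheaf $\LL$ and the prime-to-$\ell$ Hecke correspondences extend to it, and the latter remain finite \'etale. The special fibre $X_\lambda$ has the same cohomology as $X_{K'}$, with or without compact supports.
\item The model carries an $\ell$-divisible group $\cG$ of dimension $1$ and height $n+1$, invariant under these correspondences. We identify $\U(\mathtt V_{n+1})$ at the place below $\lambda$ with $\GL_{n+1}(\Q_\ell)$, so that $\U(\mathtt V_n)$ is the upper left block and the Tate module of $\cG$ corresponds to row vectors.
\item The locus $Z\subset X_\lambda$ where the connected part $\cG^0$ has height at least $2$ is proper. It is the zero locus of the Hasse invariant on the minimal compactification $j:X_\lambda\hookrightarrow X_\lambda^*$, so $X_\lambda^*-Z$ is affine. Put $\Xo=X_\lambda-Z$.
\end{itemize}
Let $\cT_i$ be the Hecke operator which divides by the subgroups of $\cG[\ell]$ of order $\ell^i$. For a monic polynomial $P$ with roots $x_i$, put $D(P)=\prod_{i\neq i'}(x_i-\ell x_{i'})$. This is a polynomial in the coefficients of $P$. Define
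\[
D_\lambda=D(P_\lambda),\qquad P_\lambda(x)=\sum_{i=0}^{n+1}(-1)^i\ell^{i(i-1)/2}\cT_i\,x^{n+1-i}.
\]

\begin{lemma}\label{lem:Z}
Take coefficients in $\LL/p^k$ or $\LL^\vee/p^k$. Then $D_\lambda^n$ annihilates $\h^\bullet_Z(X_\lambda)$. It also annihilates $\h^i_c(X_{K'})$ for $i>n$ and $\h^i(X_{K'})$ for $i<n$.
\end{lemma}
\begin{proof}
The moduli space of subgroups of $\cG[\ell]$ of order $\ell^i$ is a parahoric model in the Drinfeld case, so it is regular \cite[Chapter 3]{RZ}. Its two projections are finite, hence flat. The trace for a finite flat map commutes with base change. Thus $\cT_i$ acts compatibly on the cohomology of both fibres and on $\h^\bullet_c(Z_h)$, where $Z_h$ is the stratum on which $\cG^0$ has height $h$.

On the perfection of $Z_h$, let $\mathcal F$ be division by the kernel of Frobenius on $\cG$. Let $\mathcal S_b$ be the sum over \'etale subgroups of $\cG[\ell]$ of order $\ell^b$. These operators commute. To find the multiplicities in $\cT_i$, lift a point to characteristic zero. We must count the subspaces of $\F_\ell^{n+1}$ which meet $\F_\ell^h$ in dimension $a$ and have a given $b$-dimensional image in the quotient. This gives
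\[
\cT_i=\sum_{a+b=i}\binom ha_{\!\ell}\,\ell^{(h-a)b}\mathcal F^a\mathcal S_b.
\]
By the Gaussian binomial theorem,
\[
P_\lambda(x)=\prod_{a=0}^{h-1}(x-\ell^a\mathcal F)\cdot\sum_b(-1)^b\ell^{b(b-1)/2+hb}\mathcal S_b\,x^{n+1-h-b}.
\]
Hence $D_\lambda=0$ on $\h^\bullet_c(Z_h)$ for $2\leq h\leq n+1$, and $D_\lambda^n=0$ on $\h^\bullet(Z)$. Transposition replaces the roots $x_i$ by $\ell^n/x_i$, so it changes $D_\lambda$ by a unit. The first claim follows by Poincar\'e duality.

By Artin vanishing on $X^*_\lambda-Z$, applied to the extension by zero of the coefficients, the map $\h^i_Z(X_\lambda)\to\h^i_c(X_\lambda)$ is surjective for $i>n$. This proves the second claim, and the third is its dual.
\end{proof}

Fix one such place $\lambda_0$, above a prime $\ell_0$, and put $\tq=D_{\lambda_0}^n$. Take coefficients $\LL$ or $\LL^\vee$ and any level hyperspecial above $\ell_0$. Then $\tq$ kills $\h^i_c$ for $i>n$, $\h^i$ for $i<n$, and the torsion of $\h^n$. We write $\theta(\cdot)$ for the eigenvalue of a Hecke operator on $\pr$. Temperedness gives $\theta(\tq)\neq0$.

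By Kostant's theorem the rational boundary cohomology is induced from characters which are non-unitary on the split centre of the Levi subgroup. So it contains no tempered eigensystem. It follows that $\pi_{n+1}$ contributes only to the interior cohomology $\h^n_!$, which is a semisimple Hecke module. The analogous statement holds for $\pi_n$.

We may therefore choose a finite set of primes $S\ni p,\ell_0$, containing all primes excluded above or at which any of our data ramify, and a Hecke correspondence $\tp$ on $(X,\LL)$ supported at $S$, such that:
\begin{itemize}
\item $\tp$ kills $\h^i(X,\LL/p^k)$ for all $k$ and all $i\neq n$;
\item on $\h^n(X,\LL)$ we have $\tp=\iota\circ\pr$ for an equivariant embedding $\iota$ of $T_{n+1}$ into the image of $\h^n_c(X,\LL)$, and $\theta(\tp)=\pr\circ\iota\neq0$.
\end{itemize}

\subsection{Integral Abel--Jacobi classes}
Let $K_H\subseteq K'\subseteq K$, with $K'$ hyperspecial above $\ell_0$. The finite map $Y\to X_{K'}$ gives a Gysin morphism of Galois complexes
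\[
R\Gamma_c(Y,\LL_n^\vee)\to R\Gamma_c(X_{K'},\LL)(1)[2].
\]
Follow it by $\tq$, and precede it by a fixed Hecke operator which kills $\h^{n-2}_c(Y,\LL_n^\vee)$ and is a non-zero scalar on $\pi_n$. The cone then gives an extension of $\h^{n-1}_c(Y,\LL_n^\vee)$ by $\h^n_c(X_{K'},\LL)(1)$. Pulling back along the dual of $\pr_{v_n}$, we get
\[
z_{K'}\in\h^1\big(E,T_n\otimes\h^n_c(X_{K'},\LL)(n)\big).
\]
Under Poincar\'e duality this is the Abel--Jacobi class of the graph of $Y\to X_{K'}$, modified by the two Hecke operators. After rescaling $\cZ$ by a non-zero constant, we therefore have
\begin{equation}\label{eq:AJ}
[K:K']\,\pr_{v'}(z_{K'})=\cZ(v_n\otimes v')\qquad\text{for }v'\in\pi_{n+1,f}^{K'}.
\end{equation}
Like any Abel--Jacobi class, the image of $z_{K'}$ in the stable part of the cohomology is de Rham above $p$ (cf.\ \cite{NN}). Indeed, the extension is a subquotient of the relative cohomology of a morphism of Kuga--Sato varieties.

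\section{Tame norm relation}
\subsection{Local notations}
In this section and the next, fix a prime $\ell\notin S$ which splits completely in $E'$, and an embedding $\overline E\hookrightarrow\overline\Q_\ell$ inducing $\lambda$. Define $K_1\subset K_0\subset K$ by requiring the last row at $\lambda$ to be congruent modulo $\ell$ to $(0,\dots,0,1)$ and to $(0,\dots,0,*)$ respectively. Note that $K_H\subseteq K_1$. Put $X_i=X_{K_i}$. Then $X_1$ classifies non-zero points of $\cG[\ell]$, and $X_1\to X_0$ is \'etale with group $\Delta=\F_\ell^\times$.

Let $\cU$ be the double coset operator of $\diag(1,\dots,1,\ell^{-1})$ at level $K_0$ or $K_1$. On cohomology the same letter denotes its transpose. One set of coset representatives serves at both levels, so $\cU$ commutes with $\Delta$ and with the trace from $X_1$ to $X_0$.

Let $\alpha_1,\dots,\alpha_n$ and $\beta_1,\dots,\beta_{n+1}$ be the Satake parameters of $\pi_n$ and $\pi_{n+1}$ at this place, and assume that the $\beta_j$ are distinct. The $K_0$-fixed vectors in the local component of $\pi_{n+1}$ form a space of dimension $n+1$, on which $\cU$ has eigenvalues $u_j=\ell^{n/2}\beta_j^{-1}$. Assume that these lie in $\Or$. Put $Q_j(x)=\prod_{i\neq j}(x-u_i)$ and
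\[
\pr_j=\pr\circ\Tr^{X_1}_X\circ\,Q_j(\cU):\h^n_c(X_1,\LL)\to T_{n+1}.
\]

\subsection{Zeta integral computation}
\begin{prop}\label{prop:norm}
In $\h^1(E,V)$ we have
\[
\pr_j(z_{K_1})=u_j^n\prod_{i=1}^n\big(1-\ell^{-1/2}\alpha_i\beta_j\big)\cdot z.
\]
\end{prop}
\begin{proof}
By \eqref{eq:AJ}, the left side is $\cZ(v_n\otimes Q_j(\cU)v_{n+1})$. By multiplicity one \cite{AGRS}, its ratio to $z$ can be computed with the invariant functional
\[
\mathfrak z(W',W)=\int_{N_n\backslash\GL_n(\Q_\ell)}W'(g)\,W(\diag(g,1))\,dg
\]
on the Whittaker models. Let $W'$ and $W$ be the normalized spherical functions, and let $\delta_B$ be the modulus character of $\GL_{n+1}$. For $\underline a=(a_1\geq\dots\geq a_n\geq0)$, Shintani's formula gives
\[
(\cU^kW)(\ell^{(\underline a,0)})=\ell^{nk}W(\ell^{(\underline a,-k)})=\delta_B^{1/2}(\ell^{(\underline a,0)})\,\frac{\det\big(\beta_i^{a_1+n},\dots,\beta_i^{a_n+1},u_i^k\big)_i}{\prod_{i<i'}(\beta_i-\beta_{i'})}.
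\]
Applying $Q_j(\cU)$ replaces the last column by $(Q_j(u_i))_i$, which has one non-zero entry. Expanding along that column, we find
\[
(Q_j(\cU)W)(\ell^{(\underline a,0)})=\delta_B^{1/2}(\ell^{(\underline a,0)})\,u_j^n\,s_{\underline a}\big((\beta_i)_{i\neq j}\big),
\]
where $s_{\underline a}$ is the Schur polynomial. Both $W$ and $Q_j(\cU)W$ are fixed by $\GL_n(\Z_\ell)$ and vanish at $\ell^{(\underline a,0)}$ for all other $\underline a$. Cauchy's identity now gives
\[
\mathfrak z(W',W)=\prod_{i,k}(1-\ell^{-1/2}\alpha_i\beta_k)^{-1},\qquad
\mathfrak z(W',Q_j(\cU)W)=u_j^n\prod_{i}\prod_{k\neq j}(1-\ell^{-1/2}\alpha_i\beta_k)^{-1}.
\]
Their ratio is as claimed.
\end{proof}

\section{Integrality on the Igusa cover}\label{sec:Igusa}
\subsection{Restriction to the Igusa cover}
Put $N=\ell-1$, fix a generator $\delta$ of $\Delta$, and put $\eps=\delta-1$. Let $\varphi$ be an arithmetic Frobenius at $\lambda$. Let $\TT$ be the spherical Hecke algebra over $\Or$ at the split places prime to $S$ and $\ell$.

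The Igusa cover $\Ig=\mathrm{Isom}(\mu_\ell,\cG^0[\ell])$ is an \'etale $\Delta$-cover of $\Xo$. Let $\cE$ be the associated local system with fibre $\Or[\Delta]/(N,\eps^2)$. There is an exact sequence
\begin{equation}\label{eq:E}
0\to\LL/N\xrightarrow{\ \eps\ }\LL\otimes\cE\to\LL/N\to0.
\end{equation}

The cover lifts to the formal completion of the model along $\Xo$. This lift is smooth, so its rigid generic fibre has the same cohomology as $\Ig$ \cite[\S3.5]{Huber}. Evaluation at a primitive $\ell$-th root of unity maps the generic fibre to $X_1$. We obtain a map
\[
\res:\h^n(X_1,\LL)\to\h^n(\Ig,\LL)\to\h^n(\Xo,\LL\otimes\cE)
\]
which commutes with $\Delta$ and $\TT$. Inertia at $\lambda$ acts on this construction only through the root of unity. So there is an element $\tau$ of inertia, mapping to a generator of $\Gal(\Q_\ell(\mu_\ell)/\Q_\ell)$, such that
\begin{equation}\label{eq:tau}
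\res\circ\,\tau=\delta\circ\res.
\end{equation}
Modulo $\eps$, the map $\res$ is the trace to $X_0$ followed by a $\varphi$-equivariant map to $\h^n(\Xo,\LL/N)$. On classes pulled back from $X$, this last map is restriction from $X_\lambda$ to $\Xo$.

\subsection{Derivatives of Hecke eigenvalues}
The point of the next proposition is that $\theta(D_\lambda)$ does not appear in (3).

\begin{prop}\label{prop:Igusa}
There are constants $k\geq0$ and $c_0,c_1\in\Or-\{0\}$ with the following property. Let $x\in T_{n+1}$ and $x^*\in T_{n+1}^\vee$ satisfy $\varphi x=\nu x$ and $x^*\circ\varphi=\nu x^*$ with $\nu\in\Or^\times$, and let $\cT\in\TT$. Then there exist $b\in\Or$ and an $\Or$-linear map $\Lambda:\h^n(\Xo,\LL\otimes\cE)\to\Or/N$ such that:
\begin{enumerate}
\item the functional $\Lambda\circ\eps$ on $\h^n(\Xo,\LL/N)$ is killed by $\varphi-\nu$ and by $\cT-\theta(\cT)$;
\item its restriction to $\h^n(X,\LL)$ is $c_1\theta(D_\lambda)^k\,x^*\circ\pr$;
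\item if $\tilde x\in\h^n(\Xo,\LL\otimes\cE)$ lifts an $\Or$-multiple of $\iota(x)$, then
\[
c_0\,x^*(x)\,\Lambda\big((\cT-\theta(\cT))\tilde x\big)=b\,\Lambda(\eps\tilde x).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Put $B=\Or/N^2$ and let $R=B[\varphi,\cT]$ be the polynomial ring. Let $B_0$ be $B$ with $\varphi$ and $\cT$ acting by $\nu$ and $\theta(\cT)$. Call a sheaf on $X_\lambda$ equivariant if its two pullbacks to the correspondences making up $\cT$ are identified.

Finite correspondences act on Godement cochains formed with the $\overline\F_\ell$-points, and correspondences at different primes commute. So geometric cochains send complexes of equivariant $B$-sheaves to the derived category $D(R)$. With coefficients $\LL/N^2$, the decomposition $X_\lambda=Z\sqcup\Xo$ gives a triangle
\[
C_Z\to C\to C^{\mathrm{ord}}
\]
in $D(R)$, on which $D_\lambda$ and $\tp$ act.

\emph{Step 1: maps on the whole special fibre.} The Koszul resolution shows that $\Ext^s_R(B_0,\cdot)=0$ for $s>2$. Since $B$ is self-injective, the same holds for $\Ext^s_R(\cdot,B_0)$. The operator $\tp$ kills $\h^i(C)$ for $i\neq n$. Hence $\tp^2$ kills the kernels and cokernels of
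\[
\Hom(B_0[-n],C)\to\Hom_R(B_0,\h^n(C)),\qquad\Hom(C,B_0[-n])\to\Hom_R(\h^n(C),B_0).
\]
The functional $x^*\circ\pr\circ\tp$ is defined on $\h^n(C)$. So there are morphisms $i:B_0[-n]\to C$ and $r:C\to B_0[-n]$ which induce $\iota(x)$ and $x^*\circ\pr$, up to fixed powers of $\theta(\tp)$. After replacing $r$ by $r\circ\tp^2$, we also have $r\circ D_\lambda=\theta(D_\lambda)r$.

\emph{Step 2: passage to the ordinary locus.} The cohomology of $C_Z$ lies in degrees $0$ to $2n$. By Lemma~\ref{lem:Z}, $D_\lambda^{n(2n+1)}$ is therefore zero on $C_Z$ in $D(R)$. So $r\circ D_\lambda^{n(2n+1)}$ factors through a morphism $r':C^{\mathrm{ord}}\to B_0[-n]$.

The operator $\tp D_\lambda^n$ kills $\h^{n-1}(\Xo,\LL/N)$. It commutes with the connecting map of \eqref{eq:E}, because all the correspondences preserve the torsor $\Ig$. For those at $\lambda$, this holds because an isogeny between forms of $\mu_{\ell^\infty}$ is a power of $\ell$ times an isomorphism. Replace $r'$ by $r'\circ\tp D_\lambda^n$ and $r$ by $r\circ\tp$. Then
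\begin{equation}\label{eq:r}
r'|_C=\theta(D_\lambda)^k\,r
\end{equation}
for a constant $k$. Moreover, the functional induced by $r'$ on $\h^n(\Xo,\LL/N)$ vanishes on the kernel of $\eps$. As $\Or/N$ is self-injective, this functional has the form $\Lambda\circ\eps$. This gives (1) and (2).

\emph{Step 3: the Hodge bundle.} The line bundle $\omega$ of invariant differentials of $\cG$ is equivariant. By the Kummer sequence it defines a morphism $\mathrm{ch}:\Z/N^2\to\mu_N[2]$ in the derived category of equivariant sheaves on all of $X_\lambda$.

On $\Xo$, the standard differential on $\mu_\ell$ identifies $\omega^{\pm1}$ with the bundle induced from $\Ig$ along $\Delta=\mu_N\subset\mathbb G_m$. Thus $\mathrm{ch}=\pm\partial\circ\mathrm{ig}$ on $\Xo$. Here $\mathrm{ig}:\Z/N^2\to\mu_N[1]$ is the class of the torsor, and $\partial$ is the connecting map for
\[
0\to\mu_N\to\mu_{N^2}\to\mu_N\to0.
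\]
Tensor with $\LL/N^2$, take cochains, and trivialize $\mu_N$ by $\delta$. The morphism $r'$ is $R$-linear, so it commutes with $\partial$. By \eqref{eq:r},
\begin{equation}\label{eq:Bock}
\pm\,\partial(r'\circ\mathrm{ig}\circ i)=\theta(D_\lambda)^k\,(r\circ\mathrm{ch}\circ i)\quad\text{in }\Ext^2_R(B_0,B_0/N)=\Or/N.
\end{equation}

The Koszul complex identifies a class in $\Ext^1_R(B_0,B_0/N)$ with the pair $(w_\varphi,w_\cT)$ of values of $\varphi-\nu$ and $\cT-\theta(\cT)$ on a lift of $1$. On $B_0\otimes\mu_{N^2}$ these two operators act by $\nu N$ and $0$. Hence $\partial(w_\varphi,w_\cT)=\pm\nu w_\cT$.

Now let $\tilde x$ lift $a\cdot i(1)$, with $a\in\Or$. Pull back \eqref{eq:E} along $a\cdot i$ and push it out along $r'$. This shows that the class $a\,(r'\circ\mathrm{ig}\circ i)$ has $w_\cT=\pm\Lambda((\cT-\theta(\cT))\tilde x)$. By (1), this value does not depend on the lift. From \eqref{eq:Bock} and \eqref{eq:r} we get
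\[
\Lambda\big((\cT-\theta(\cT))\tilde x\big)=a\,\theta(D_\lambda)^k\,b',\qquad\Lambda(\eps\tilde x)=a\,\theta(D_\lambda)^k\,c\,x^*(x),
\]
where $b'\in\Or$ is independent of $a$, and $c$ is a fixed power of $\theta(\tp)$. Since $i(1)$ is a fixed power of $\theta(\tp)$ times $\iota(x)$, this proves (3).
\end{proof}

\section{Construction of derivative classes}
\subsection{Automorphic set-up}
\begin{definition}\label{def:regular}
An element $\gamma\in\Gal_{E'}$ is \emph{regular} if $\chi(\gamma)=1$, if $\gamma$ has $n+1$ distinct eigenvalues in $\Phi$ on $V_{n+1}$, and if $\gamma-1$ is invertible on $V$.
\end{definition}

Fix a regular $\gamma$. By the Chebotarev density theorem, there is a sequence of primes $\ell$ as above whose Frobenius elements $\varphi=\varphi_\ell$ converge to $\gamma$. Then $\ell\to1$ in $\Z_p$, and we may assume that the $u_j$ are distinct and lie in $\Or^\times$. By regularity, $\theta(D_\lambda)$, $Q_j(u_j)$ and the factor in Proposition~\ref{prop:norm} stay away from $0$. Fix a non-principal ultrafilter on the sequence. Limits and the words ``almost all $\ell$'' refer to it.

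Let $\Sigma$ be the set of $\pi'_f$ whose duals occur in $\h^n_!(X_1,\LL\otimes\overline\Q_p)$ and are not killed by $\tq$. A cohomological representation at infinity which is not in the discrete series has cohomology in some degree less than $n$. In those degrees, $L^2$-cohomology agrees with ordinary cohomology \cite{Zucker}, so it is killed by $\tq$. Thus the members of $\Sigma$ are in the discrete series at infinity, hence cuspidal \cite{Wallach}, and Hypothesis~\ref{hyp} applies to them.

The image of $\TT$ in the endomorphisms of cohomology is closed. So, by Chebotarev, each $g\in\Or[\Gal_E]$ gives an element $\ta(g)\in\TT$ which acts by $\tr\rho_{\pi'}(g)$ for every $\pi'\in\Sigma$. Likewise there is $\mathtt D\in\TT$ which acts by $D(\det(x-\rho_{\pi'}(\varphi)))$.

Fix elements $g_i\in\Gal_E$ which form a basis of $\End(V_{n+1})$. Put $\mathtt B=(\ta(g_ig_j))$ and $\td=\det\mathtt B$. Then $\theta(\td)$ is a non-zero constant. If $\td$ does not kill $\pi'$, then $\rho_{\pi'}$ is absolutely irreducible.

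For $i=0,1$, let $M_i$ be the image of $\h^n_c(X_i,\LL)$ in the summand of $\h^n_!(X_i,\LL\otimes\Phi)$ on which $\tq\td$ is invertible. Since $\tq$ kills torsion,
\begin{equation}\label{eq:ker}
\tq^2\td\cdot\ker\big(\h^n_c(X_i,\LL)\to M_i\big)\subseteq\ker\big(\h^n_c(X_i,\LL)\to\h^n(X_i,\LL)\big).
\end{equation}
By Hypothesis~\ref{hyp}, $M_1\otimes\overline\Q_p$ is a direct sum of irreducible representations $\rho_{\pi'}$. The following identities therefore hold on $M_1$, for all $g\in\Gal_E$:
\begin{align}
\textstyle\sum_{i,j}\mathrm{adj}(\mathtt B)_{ij}\,g_i\,g\,g_j&=\td\,\ta(g),\label{eq:Casimir}\\
(\tau-1)g(\tau-1)&=\ta(g(\tau-1))\,(\tau-1),\label{eq:rank}\\
\ta(g^\cc)&=\chi(g)^{-n}\ta(g^{-1}).\label{eq:dual}
\end{align}
The first is the formula $\sum e_ixe^i=\tr x$ for dual bases of a matrix algebra. For the second, a generic representation with a $K_1$-fixed vector has conductor at most $1$ \cite{JPSS}, so $\rho_{\pi'}(\tau)-1$ has rank at most $1$.

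\begin{lemma}\label{lem:control}
\begin{enumerate}
\item With coefficients $\LL$ or $\LL^\vee$, the operator $\tq^n$ kills the kernel and cokernel of the trace $\h^n_c(X_1)_\Delta\to\h^n_c(X_0)$.
\item The kernel of $(M_1)_\Delta\to M_0$ is killed by some $\te_0\in\TT[\tq]$ for which $\theta(\te_0)$ is a non-zero constant.
\item Put $\te_j=\te_0\,\tp\,\mathtt D\,Q_j(\cU)$ for $1\leq j\leq n+1$. Then $\te_j(M_1)_\Delta$ is generated by $n+1$ elements. The operator $\te_j$ acts on this module and on $\pr_j$ by one scalar, whose limit is non-zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In the spectral sequence $\h_s(\Delta,\h^t_c(X_1))\Rightarrow\h^{t-s}_c(X_0)$, the $n$ rows with $t>n$ are killed by $\tq$.

(2) The kernel of $\h^n_c(X_0,\LL)\to\h^n(X_0,\LL)$ is zero if $X_0$ is proper. Otherwise it is a quotient of the sum of the stalks of $R^{n-1}j_*\LL$ at the cusps. The boundary Shimura data are tori, so Pink's theorem \cite{Pink} shows that $\Gal_E$ acts on this sum through an abelian quotient.

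Let $J$ be the kernel in (2). By \eqref{eq:ker} and (1), the module $\tq^{n+2}\td J$ is killed by the ideal of $\Or[\Gal_E]$ generated by the elements $gg'-g'g$. As $V_{n+1}$ is absolutely irreducible of dimension at least $2$, this ideal contains a fixed $w$ with non-zero trace on $V_{n+1}$. By \eqref{eq:Casimir}, we may take $\te_0=\tq^{n+2}\td^2\ta(w)$.

(3) Let $\pi'$ contribute to $M_0$. If it is ramified at $\lambda$, then its monodromy is non-zero. Two eigenvalues of $\varphi$ then have ratio $\ell$, so $\mathtt D$ kills it. If it is unramified at $\lambda$, then $\tp$ kills it unless $\pi'_f=\pi_{n+1,f}$. In that case the image of $\tp\,Q_j(\cU)$ is a single copy of $V_{n+1}$. By (2), $\te_0$ factors through the map to $M_0$. The claim follows, with scalar $\theta(\te_0\tp\mathtt D)Q_j(u_j)$.
\end{proof}

\subsection{Deformations}
Put $\Phi_3=\Phi[\eps]/\eps^3$ and $\mathfrak G=\prod_\ell\Gal_E$. Taking limits gives homomorphisms $\prod_\ell\Or\to\Phi$ and $\mathfrak G\to\Gal_E$. The second sends $\varphi=(\varphi_\ell)$ to $\gamma$, and we use it to view $V_m$, $z$ and $s$ as objects over $\mathfrak G$. Define
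\[
\mathbf M=\Big(\prod_\ell M_1/\eps^3M_1\Big)\otimes_{\prod_\ell\Or}\Phi.
\]
This is a $\Phi_3[\mathfrak G]$-module, on which any sequence of Hecke operators acts.

\begin{prop}\label{prop:deform}
For each $j$, the module $\mathbf M$ has a direct summand $\tV_j$, stable under $\mathfrak G$ and $\prod_\ell\TT$, with the following properties.
\begin{enumerate}
\item It is free over $\Phi_3$, and $\pr_j$ identifies $\tV_j/\eps$ with $V_{n+1}$.
\item The classes $z_{K_1}$ give a cocycle $\mathfrak G\to V_n\otimes\tV_j(n)$ which lifts a non-zero multiple of the class $z$.
\item For $g\in\mathfrak G$, the operator $\ta(g)$ acts on $\tV_j$ by $\tr(g\mid\tV_j)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $c\neq0$ be the limit in Lemma~\ref{lem:control}(3). Then $\te_j(\te_j-c)=0$ on $\mathbf M/\eps$, so the cube of this operator vanishes on $\mathbf M$. Let $\tV_j$ be the generalized $c$-eigenspace of $\te_j$. It is cut out by a polynomial in $\te_j$, and $\pr_j$ factors through it. The lemma also gives $\dim\tV_j/\eps\leq n+1$.

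Choose integral cocycles for the $z_{K_1}$. The identity of Proposition~\ref{prop:norm} holds for cocycles up to coboundaries of elements of $V$. These elements are bounded, since $\h^0(E,V/T)$ is finite. So the identity passes to the limit, and this gives (2). Since $z\neq0$, it also shows that $\pr_j:\tV_j/\eps\to V_{n+1}$ is non-zero. By irreducibility it is an isomorphism.

Let $x^*\in T_{n+1}^\vee$. A non-zero constant multiple of $x^*\circ\pr_j$ is the trace to $X_0$ followed by cup product with a class in $\h^n_c(X_0,\LL^\vee(n))$. By Lemma~\ref{lem:control}(1), a further constant multiple of that class is the trace of some $h^\vee\in\h^n_c(X_1,\LL^\vee(n))$. By \eqref{eq:ker}, the map
\[
h\mapsto\sum_{d\in\Delta}\langle d^{-1}\tq^2\td h,h^\vee\rangle\,d
\]
factors through an $\Or[\Delta]$-linear map $M_1\to\Or[\Delta]$. Let $x^*$ run over a basis and take limits. As $N\to0$ in $\Z_p$, we get a $\Phi_3$-linear map $\tV_j\to\Phi_3^{n+1}$. It is an isomorphism modulo $\eps$ and its target is free, so it is an isomorphism. This proves (1).

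The image of $\mathfrak G$ spans $\End_{\Phi_3}(\tV_j)$, so the Hecke operators act by scalars. By \eqref{eq:Casimir}, $\ta$ extends to a $\Phi_3$-linear functional on this matrix algebra. It vanishes on commutators and $\ta(1)=n+1$, so it is the trace.
\end{proof}

A choice of basis identifies $\tV_j/\eps^2$ with $V_{n+1}\oplus\eps V_{n+1}$. An element $g\in\mathfrak G$ then acts by $(1+\eps\xi_j(g))g$, for a cocycle $\xi_j:\mathfrak G\to\End(V_{n+1})$. Put $A_j=\xi_j(\tau)$.

\begin{prop}\label{prop:bounded}
The operators $A_1,\dots,A_{n+1}$ are the eigenprojectors of $\gamma$ on $V_{n+1}$, and $\xi_j(\tau^\cc)=-A_j^\dagger$. There is a constant $C$ such that, for a suitable basis, $\|\xi_j(g)\|\leq C\|A_j\|$ for all $g\in\mathfrak G$.
\end{prop}
\begin{proof}
The coefficient of $\eps^2$ in \eqref{eq:rank} reads $A_jgA_j=\tr(gA_j)A_j$. So $A_j$ has rank at most $1$. The tame relation $\varphi\tau\varphi^{-1}=\tau^\ell$ and $\ell\to1$ show that $A_j$ commutes with $\gamma$.

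Let $A$ be an eigenprojector of $\gamma$, with primitive eigenvector $x$ and primitive eigenfunctional $x^*$. Then $\|A\|=|x^*(x)|^{-1}$. Write $x$ and $x^*$ as limits of eigenvectors of the $\varphi_\ell$. Given $g\in\mathfrak G$, apply Proposition~\ref{prop:Igusa} to these eigenvectors with $\cT=\ta(g_\ell)$. By \eqref{eq:ker}, the maps $\Lambda\circ\res\circ\,\tq^2\td$ factor through $M_1$. Their limit is a functional $\boldsymbol\Lambda:\mathbf M/\eps^2\to\Phi$.

By Lemma~\ref{lem:control}(1), choose $h\in\h^n_c(X_1,\LL)$ whose trace is the pullback of a compactly supported lift of $\tq^n\iota(x)$. Let $\tilde x\in\mathbf M$ be given by the elements $\te_0h$. Parts (2) and (3) of Proposition~\ref{prop:Igusa} give
\begin{equation}\label{eq:ratio}
\boldsymbol\Lambda(\eps\tilde x)\neq0,\qquad\big|\boldsymbol\Lambda\big((\cT-\theta(\cT))\tilde x\big)\big|\leq|c_0|^{-1}\|A\|\,|\boldsymbol\Lambda(\eps\tilde x)|.
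\end{equation}
By Lemma~\ref{lem:control}(2), $\te_j\tilde x$ is a non-zero multiple of $Q_j(\cU)\tilde x$ modulo $\eps$. Since $\sum_jQ_j(\cU)/Q_j(u_j)=1$, we can write $\tilde x\equiv\sum_j\tilde x_j\pmod\eps$ with $\tilde x_j\in\tV_j$.

By Proposition~\ref{prop:Igusa}(1), the restriction of $\boldsymbol\Lambda\circ\eps$ to $\tV_j/\eps=V_{n+1}$ is a multiple of $x^*$. By \eqref{eq:tau}, it is unchanged by composition with $A_j$. If it is non-zero, we get $x^*\circ A_j=x^*$, which forces $A_j=A$. By \eqref{eq:ratio}, this happens for at least one $j$. There are $n+1$ choices of $A$ and $n+1$ indices. So the $A_j$ are the eigenprojectors, and exactly one $j$ contributes for our $A$.

For this $j$, write $\tr(g\mid\tV_j)\equiv\tr(g\mid V_{n+1})+\eps a'(g)\pmod{\eps^2}$. Propositions~\ref{prop:deform}(3) and~\ref{prop:Igusa}(1) give
\[
\boldsymbol\Lambda\big((\cT-\theta(\cT))\tilde x\big)=a'(g)\,\boldsymbol\Lambda(\eps\tilde x).
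\]
Thus $|a'(g)|\leq|c_0|^{-1}\|A_j\|$ for all $g\in\mathfrak G$.

In the basis $(g_i)$ of $\End(\tV_j/\eps^2)$, left multiplication by $g$ has matrix $\mathtt B^{-1}(\ta(g_igg_{i'}))_{i,i'}$. Its coefficient of $\eps$ is bounded by a constant times $\|A_j\|$. So the cocycle $\xi_j\otimes1$ on $V_{n+1}\otimes\Phi^{n+1}$ is cohomologous to one satisfying such a bound. Taking the partial trace and dividing by $n+1$ gives the same for $\xi_j$. Changing $\xi_j$ by a coboundary amounts to changing the basis.

Finally, subtract \eqref{eq:dual} for $g$ from \eqref{eq:dual} for $g\tau$. This gives $\tr(g^\cc\xi_j(\tau^\cc))=-\tr(g^\cc A_j^\dagger)$ for all $g$, so $\xi_j(\tau^\cc)=-A_j^\dagger$.
\end{proof}

\subsection{Global duality}
Operators on $V_{n+1}$ act on $V$ through the second factor. We use the same letter for a class and for a fixed cocycle representing it.

\begin{theorem}\label{thm:bound}
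Let $s\in\h^1_f(E,V)$. There is a constant $C$ such that, for every regular $\gamma$ and every eigenprojector $A$ of $\gamma$ on $V_{n+1}$,
\[
\Big|\big((\gamma-1)^{-1}Az(\gamma),s(\gamma^\cc)\big)+\eta\big((\gamma^{-1}-1)^{-1}As(\gamma),z(\gamma^\cc)\big)\Big|\leq C\|A\|.
\]
\end{theorem}
\begin{proof}
We may assume that $z$ and $\bar s$ take values in $T$ and $T^\vee(1)$. Write $A=A_j$, and take $\xi=\xi_j$ as in Proposition~\ref{prop:bounded}. Rescale the cocycle of Proposition~\ref{prop:deform}(2) and change it by a coboundary, so that it equals $z+\eps y$ modulo $\eps^2$. Then
\begin{equation}\label{eq:y}
y(gg')=y(g)+gy(g')+\xi(g)gz(g').
\end{equation}
The function $y$ is bounded, although its bound depends on $\gamma$.

\emph{Step 1: return to finite level.} Let $\widetilde T$ be the image of $\prod_\ell M_1$ in $\tV_j/\eps^2$. The proof of Proposition~\ref{prop:deform} writes this map as a limit of uniformly bounded maps on the modules $M_1$. So $\widetilde T$ is a $\mathfrak G$-stable lattice, and for each $k$ the map to $\widetilde T/p^k$ comes from surjections $M_1\to\widetilde T/p^k$ for almost all $\ell$.

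The kernels of these surjections are Galois stable for almost all $\ell$. Otherwise a sequence of counterexamples would contradict the stability of $p^k\widetilde T$. It follows that $y$ is a limit of uniformly bounded continuous functions $y_\ell$ on $\Gal_E$. By (G1), we may take them to be unramified outside $S$, $\lambda$ and $\lambda^\cc$. Again by taking a sequence of counterexamples, any congruence which holds identically for $y$ holds for almost all $y_\ell$.

\emph{Step 2: places above $p$.} Let $v\mid p$ and embed $\Gal_{E_v}$ diagonally in $\mathfrak G$. This group is topologically finitely generated. So modulo any power of $p$, the limit extension of $\Or$ by $T_n\otimes\widetilde T(n)$ agrees on $\Gal_{E_v}$ with the extension at level $\ell$, for almost all $\ell$. The latter is a quotient of the extension of $\Or$ by $T_n\otimes M_1(n)$ defined by $z_{K_1}$.

That extension is de Rham, and a de Rham extension of semistable representations is semistable. By (G2), it is semistable over a fixed field, with bounded Hodge--Tate weights. T.~Liu \cite{Liu} proves that a lattice is semistable if each of its reductions modulo $p^k$ is a quotient of a lattice in a semistable representation with weights in a fixed interval. So the extension defined by $(\xi,y)$ is de Rham at $v$.

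Consider all pairs $(\xi,y)$ on $\Gal_{E_v}$ which define de Rham extensions. Such a pair is a cocycle with values in $\Hom(V_z,V)$, where $V_z$ is the extension of $\Phi$ by $V$ defined by $z$. Being de Rham means that its class lies in $\h^1_g$. So these pairs form a finite-dimensional vector space, independent of $\gamma$. Fix a linear section of $(\xi,y)\mapsto\xi$ over its image. By (G1), we obtain on $\Gal_{E_v}$ a decomposition
\begin{equation}\label{eq:p}
y=y_0+y_1,\qquad\|y_0\|\leq C'\|\xi\|,
\end{equation}
where $C'$ is a constant and $y_1$ is a cocycle with class in $\h^1_f(E_v,V)$.

\emph{Step 3: the places $\lambda$ and $\lambda^\cc$.} The element $\tau$ acts unipotently on the limit extension, and $\ell\to1$. So $\varphi$ and $\tau$ commute on it. Since $z(\tau)=0$, equation \eqref{eq:y} gives the first formula below. The second follows in the same way.
\begin{equation}\label{eq:ytau}
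y(\tau)=(\gamma-1)^{-1}Az(\gamma),\qquad y(\tau^\cc)=-(\gamma^\cc-1)^{-1}A^\dagger z(\gamma^\cc).
\end{equation}

\emph{Step 4: reciprocity.} Choose $a\in\Or-\{0\}$ so that $a\xi$ and the functions $ay_0$ in \eqref{eq:p} are integral. Require also that $a$ kill the finite groups $\h^1(E_v,T^\vee(1))$ for $v\nmid p$ above $S$. By Proposition~\ref{prop:bounded}, we can arrange this in the form $a=a_1a_2$, where $a_1$ is a constant killing those groups, $a_2$ gives the integrality, and $|a|^{-1}\leq C\|A\|$.

By \eqref{eq:y}, the function $a_2y_\ell\bmod T$ is a cocycle for almost all $\ell$. Let $\kappa\in\h^1(E,V/T)$ be $a_1$ times its class. The local invariants of $\kappa\cup\bar s$ add up to zero. They vanish above $p$ by \eqref{eq:p}, and at the other places above $S$ by the choice of $a_1$. They vanish at all remaining places except $\lambda$ and $\lambda^\cc$, because both classes are unramified there.

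For almost all $\ell$, the exponent of $\kappa$ divides $\ell-1$. The class $\bar s$ is unramified at $\lambda$. So the invariant at $\lambda$ is, up to a universal sign, $\langle\kappa(\tau),\bar s(\varphi)\rangle$ divided by the image of $\tau$ under the tame character \cite[\S1.4]{Rubin}. The same holds at $\lambda^\cc$ with $\tau^\cc$ and $\varphi^\cc$. The tame characters of $\tau$ and $\tau^\cc$ are inverse generators of $\Z_p(1)$, because $\cc$ inverts roots of unity. Hence
\[
a\Big[\big(y(\tau),s(\gamma^\cc)\big)-\big(y(\tau^\cc),s(\gamma)\big)\Big]\in\Or.
\]
Substitute \eqref{eq:ytau} and use $(\gamma^{-1})^\dagger=\gamma^\cc$ to obtain the theorem.
\end{proof}

\section{Applications}
\subsection{The monodromy group}
Let $\mathbf G$ be the Zariski closure over $\Q_p$ of the image of $\Gal_E$ acting on $V_n\oplus V_{n+1}\oplus\Q_p(1)$. It is reductive. The representations are Hodge--Tate, so the image is open in $\mathbf G(\Q_p)$ \cite{Bog}. Let $\mathbf S$ be a maximal torus defined over $\Q_p$, and enlarge $\Phi$ to split it. Let $\mathcal N$ be the subgroup of $\Gal_{E'}$ which acts trivially on these three representations.

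Any multiplicative relation among the eigenvalues of a Frobenius element respects weights. So $\mathbf G$ contains the central cocharacter $w$ which acts on each of them by its weight. Thus $\Gal_E/\mathcal N$ has a central element acting on $V$ by a scalar different from $1$. It follows that restriction to $\mathcal N$ is injective on $\h^1(E,V)$, and likewise on $\h^1(E,V^\vee(1))$.

By \cite{Sen}, a Hodge--Tate cocharacter $h$ can be conjugated into $\mathbf S$. We normalize it so that $\chi$ has weight $-1$. Then the rational cocharacter $h_0=h-w/2$ is trivial on $\Q_p(1)$. Let $e_i$ and $f_j$ be bases of weight vectors of $V_n$ and $V_{n+1}$, with $h_0$-weights $a_i$ and $b_j$. Up to a common sign, these weights are the infinitesimal characters of $\pi_n$ and $\pi_{n+1}$ at one embedding. Perfect interlacing therefore says that, after reordering,
\begin{equation}\label{eq:interlace}
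-b_1>a_1>-b_2>\dots>a_n>-b_{n+1}.
\end{equation}

\begin{lemma}\label{lem:cyclic}
The vector $e_1\otimes f_1$ generates $V$ under $\Gal_E$. The dual basis vector generates $V^\vee$.
\end{lemma}
\begin{proof}
Choose a Borel subgroup of $\mathbf G^\circ_\Phi$ containing $\mathbf S$ for which $h_0$ is dominant. Then $e_1$ is a highest weight vector and $f_1$ is a lowest weight vector. Let $W$ and $W'$ be the irreducible $\mathbf G^\circ$-modules that they generate. The unipotent radical fixes $e_1$ and generates $W'$ from $f_1$. So $e_1\otimes f_1$ generates $e_1\otimes W'$, and hence all of $W\otimes W'$.

By Clifford's theorem and \eqref{eq:interlace}, $V_n$ is the direct sum of the distinct Galois translates of $W$. Their number divides $n$. Similarly the number of translates of $W'$ divides $n+1$. These two numbers are coprime, so $\Gal_E$ acts transitively on pairs of translates. This proves the first claim. The second is proved in the same way.
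\end{proof}

\subsection{The Selmer group}
\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp}, and assume that $V_n$ and $V_{n+1}$ are absolutely irreducible. If $z_E\neq0$, then $\h^1_f(E,V)=\Phi\cdot z_E$.
\end{theorem}
\begin{proof}
It suffices to show that every $s\in\h^1_f(E,V)$ is a multiple of $z$. Choose a $\Q_p$-rational element $\Theta\in\mathrm{Lie}\,\mathbf S$ which kills $\Q_p(1)$ and has the following properties, where $\nu_i$ is its eigenvalue on $e_i\otimes f_1$:
\begin{itemize}
\item $\Theta$ has distinct eigenvalues on $V_{n+1}$ and is invertible on $V$;
\item $\nu_i\neq\nu_1$ for $i\neq1$, and $\nu_i\neq-\nu_1$ for all $i$.
\end{itemize}
This is possible because each condition asks that certain linear forms be non-zero, and by \eqref{eq:interlace} these forms are non-zero at $h_0$. After multiplying $\Theta$ by a power of $p$, we may assume that $\exp\Theta$ is the image of some $\gamma_0\in\Gal_{E'}$. Let $A$ be the projector of $V_{n+1}$ onto $f_1$.

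For $\sigma\in\mathcal N$, the elements $\gamma=\sigma\gamma_0^{p^k}$ are regular, and $A$ is an eigenprojector of each. As $k\to\infty$, we have $p^k(\gamma^{\pm1}-1)^{-1}\to\pm\Theta^{-1}$ on $V$. We also have $z(\gamma)\to z(\sigma)$, since
\[
z(\gamma_0^{p^k})=(\gamma_0^{p^k}-1)(\gamma_0-1)^{-1}z(\gamma_0)\to0.
\]
The same holds for $s$, $\bar z$ and $\bar s$. Multiply the expression in Theorem~\ref{thm:bound} by $p^k$ and let $k\to\infty$. We find
\begin{equation}\label{eq:residue}
\langle\Theta^{-1}Az(\sigma),\bar s(\sigma)\rangle=\eta\,\langle\Theta^{-1}As(\sigma),\bar z(\sigma)\rangle\qquad\text{for all }\sigma\in\mathcal N.
\end{equation}

On $\mathcal N$, the map $(z,s,\bar z,\bar s)$ is a $\Gal_E$-equivariant homomorphism to $V^{\oplus2}\oplus V^\vee(1)^{\oplus2}$. Let $\mathcal W$ be the $\Phi$-span of its image. It is a subrepresentation, so it is stable under $\Theta$. We view $z,s,\bar z,\bar s$ as equivariant linear maps on $\mathcal W$. A quadratic form which vanishes on an additive subgroup vanishes on its span. So \eqref{eq:residue} holds on all of $\mathcal W$.

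Let $z_1$ and $s_1$ be the coefficients of $e_1\otimes f_1$ in $z$ and $s$. These linear forms factor through the $\nu_1$-eigenspace of $\Theta$ in $\mathcal W$. Let $\bar z_1$ and $\bar s_1$ be the values of $\bar z$ and $\bar s$ on $e_1\otimes f_1$. These factor through the $(-\nu_1)$-eigenspace. Take $x$ and $x'$ in these two eigenspaces, and apply \eqref{eq:residue} to $x+x'$. By the choice of $\Theta$, we have $Az(x')=As(x')=0$, while $Az(x)$ and $As(x)$ are multiples of $e_1\otimes f_1$. We obtain
\[
z_1(x)\,\bar s_1(x')=\eta\,s_1(x)\,\bar z_1(x').
\]

The subrepresentation $\bar z(\mathcal W)$ is non-zero, so Lemma~\ref{lem:cyclic} shows that $\bar z_1\neq0$. Hence $s_1=cz_1$ for some $c\in\Phi$. The subrepresentation $(s-cz)(\mathcal W)$ of $V$ is then killed by a generator of $V^\vee$, so it is zero. Thus $s-cz$ vanishes on $\mathcal N$, and $s=cz$ in $\h^1(E,V)$.
\end{proof}

\begin{cor}\label{cor:all}
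Assume Hypothesis~\ref{hyp}. Suppose that for each $m\in\{n,n+1\}$, either $m\leq3$ or $\Pi_m$ is square-integrable at some finite place. Then \eqref{eq:BK} holds for every prime $p$.
\end{cor}
\begin{proof}
For $m\leq3$, the representation $V_m$ is absolutely irreducible by \cite[\S2]{BR}. If $\Pi_m$ is square-integrable at $v$, then the Weil--Deligne representation of $V_m$ at $v$ is indecomposable, whether or not $v$ divides $p$ \cite{Car1,Car2}. As $V_m$ is semisimple, it is again absolutely irreducible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sym}]
By Serre's open image theorem, every symmetric power of $V_p\mathcal A$ is absolutely irreducible over $E$. The Clebsch--Gordan formula gives $V=\bigoplus_{k=1}^n\mathrm{Sym}^{2k-1}(V_p\mathcal A)(1-k)\otimes\Phi$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\end{document}
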